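\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{$\Box$\medskip}

\begin{document}

\title{The Spectrum of Inertial Waves in a Spherical Shell via Wick Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In this paper, we study the small oscillations of a rotating inviscid fluid between two concentric spheres. For every size of the core, we prove that the absolutely continuous spectrum fills the whole inertial band, so the inertial modes are not complete. On an open dense set of frequencies, we prove a limiting absorption principle and show that the classical toroidal modes account for all of the singular spectrum. The proof treats a complex frequency as a Wick rotation, which we control on a complex contour built from the ray dynamics.
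\end{abstract}

\tableofcontents

\section{Introduction}

Small perturbations of an incompressible inviscid fluid, rotating rigidly about the $z$ axis in a container $\Omega\subset\mathbb R^3$, satisfy in suitable units
\begin{equation}
\partial_tu+e_z\times u+\nabla p=0,\qquad \dv u=0,\qquad u\cdot n|_{\partial\Omega}=0 .
\end{equation}
Let $\mathcal H\subset L^2(\Omega;\mathbb C^3)$ be the orthogonal complement of the gradients and let $\mathbb P$ be the projection onto it. With $Cu=ie_z\times u$, the system reads $\partial_tu=i\mathcal Pu$, where $\mathcal P=\mathbb PC$ is the \textit{Poincar\'e operator}. It is self-adjoint on $\mathcal H$ with norm at most one, and its eigenvectors are called \textit{inertial modes}. Whether they are complete in a given container is a classical question \cite{Greenspan}. In a ball they are. The standard model of a liquid planetary core, however, is the shell
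\begin{equation}
\Omega=\{\eta<|x|<1\},\qquad 0<\eta<1 .
\end{equation}
Since the 1969 work of Stewartson and Rickard \cite{SR}, the core has been expected to destroy nearly all of the modes, leaving continuous spectrum. To our knowledge, no proof of continuous spectrum or of incompleteness was available for any shell. We give one for every shell.

The difficulty is that at a frequency $0<|\omega|<1$, the pressure solves a boundary value problem for the wave equation
\begin{equation}\label{eq:wave}
\Big(\partial_{x_1}^2+\partial_{x_2}^2-\frac{1-\omega^2}{\omega^2}\,\partial_z^2\Big)p=0 .
\end{equation}
Our reading of a complex frequency as a Wick rotation follows Amar's work on Feynman propagators \cite{Amar}, and our method resembles his. He rotates the lapse of a Lorentzian metric into the complex plane, which gives the wave operator an imaginary part of one sign. He then works on spaces defined by a complex contour that contributes the same sign. The Fredholm theory becomes uniform in the angle, and information passes from the elliptic problem to the hyperbolic one. In (\ref{eq:wave}), with $z$ as time, moving $\omega$ off the real axis is precisely a complex change of the lapse. Our task is to find a matching contour.

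Section \ref{sec:wick} develops the Fredholm theory assuming that the contour exists. Section \ref{sec:rays} constructs it for a dense set of frequencies. Section \ref{sec:modes} identifies the surviving modes and concludes.

\subsection{Summary of Results}

The operator $\mathcal P$ is the direct sum of its restrictions $\mathcal P_m$ to fields of azimuthal number $m\in\mathbb Z$. For $m\geq1$ the \textit{toroidal mode} $x\times\nabla(x_1+ix_2)^m$ has frequency $\omega_m=1/(m+1)$, and its complex conjugate has frequency $\omega_{-m}=-\omega_m$. These fields are tangent to all spheres centered at the origin, so they are modes of every shell. When $m=0$, references to $\omega_m$ below should be omitted.

\begin{theorem}\label{thm:main}
For every $0<\eta<1$ there is an open dense set $\mathcal G\subset(-1,1)$ such that the following hold for every $m\in\mathbb Z$.
\begin{itemize}
\item[(a)] If $f,g$ have azimuthal number $m$ and extend to entire functions on $\mathbb C^3$, then $\langle(\mathcal P-\omega)^{-1}\mathbb Pf,g\rangle$ continues holomorphically from $\im\omega>0$ across $\mathcal G\setminus\{\omega_m\}$.
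\item[(b)] The spectrum of $\mathcal P_m$ in $\mathcal G\setminus\{\omega_m\}$ is purely absolutely continuous. If $\omega_m\in\mathcal G$, its eigenspace is spanned by the toroidal mode.
\item[(c)] The absolutely continuous spectrum of $\mathcal P_m$ is $[-1,1]$. In particular, the inertial modes of azimuthal number $m$ are not complete.
\end{itemize}
\end{theorem}

The eigenvalues are identified through a rigidity statement which needs no assumption on the rays.

\begin{theorem}\label{thm:rigid}
Every inertial mode with frequency $0<|\omega|<1$ that is real analytic in the open shell is a multiple of a toroidal mode.
\end{theorem}

We do not show that the complement of $\mathcal G$ has measure zero. We also do not exclude singular continuous spectrum, or non-analytic modes, on that nowhere dense set.

\subsection{Comparison with Previous Work}

The polynomial modes of the ball go back to Bryan \cite{Bryan}. Proofs of completeness for balls and ellipsoids are given in \cite{IJW,BR}. For the shell, the closest work is that of Rieutord, Georgeot and Valdettaro \cite{RGV}. They found that rays generically converge to periodic attractors, and argued from planar models and computations that only the toroidal modes survive. Our theorems make this picture rigorous to the extent stated above. Intervals of continuous spectrum for a related Dirichlet problem in containers with edges were obtained by Troitskaya \cite{Tro}.

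The spectral theory of attractors was developed by Colin de Verdi\`ere and Saint-Raymond \cite{CS} on closed surfaces, and by Dyatlov, Wang and Zworski \cite{DWZ} in planar domains. The latter assume Morse--Smale dynamics, and that each family of rays is tangent to the boundary exactly twice. J\'ez\'equel and Wang \cite{JW} make the planar problem elliptic by deforming the domain into the complex. Our contour is of their kind: it lies in physical space, whereas the contours of \cite{Amar} lie in the frequency plane. We extract spectral information from it as Aguilar and Combes did \cite{AC}. The shell falls outside these results because it has an axis and because rays graze the core, which makes the ray map discontinuous. We also have to prove the dynamical hypothesis. For this we vary the ray directions to control the connections between singular points, in the spirit of Peixoto \cite{Peixoto}.

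\subsection{Notation}

\begin{itemize}
\item We write $x=(x_1,x_2,z)$ and $\zeta=x_1+ix_2=re^{i\varphi}$. A covector at $x$ is \textit{meridional} if it annihilates $\partial_\varphi$. On the axis, every covector is meridional.
\item A function or field has azimuthal number $m$ if its pullback by the rotation of angle $\varphi$ is $e^{im\varphi}$ times itself. We denote by $H^1_m$ the functions and by $L^2_m$ the fields of this type, and by $X_m$ the space $H^1_m$ modulo constants. The entire fields form a dense subspace $\mathcal A_m\subset L^2_m$.
\item $WF_A$ is the analytic wavefront set. For a solution of a homogeneous equation with analytic coefficients, it lies in the characteristic set. For a solution of (\ref{eq:wave}), it is invariant along null bicharacteristics \cite[Theorems 8.6.1 and 8.6.13]{Hor}.
\end{itemize}

\section{Wick Rotation of the Pressure Equation}\label{sec:wick}

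Complex conjugation replaces $(\omega,m)$ by $(-\bar\omega,-m)$, so in this section and the next we only consider positive frequencies.

\subsection{The Resolvent and Escape Fields}

For $\omega\neq0,\pm1$ we have
\begin{equation}
M_\omega:=(C-\omega)^{-1}=G_\omega+\frac{C}{1-\omega^2},\qquad G_\omega=\mathrm{diag}\Big(\frac{\omega}{1-\omega^2},\frac{\omega}{1-\omega^2},-\frac1\omega\Big).
\end{equation}
The equation $(\mathcal P-\omega)u=\mathbb Pf$ says that $u=M_\omega(f+\nabla p)$ for some $p$, and that $u$ is orthogonal to gradients. Let $L_\omega=\nabla^*M_\omega\nabla:X_m\to X_m^*$. For $\im\omega>0$ the matrix $M_\omega$ has positive imaginary part, so $L_\omega$ is invertible and
\begin{equation}\label{eq:res}
R(\omega):=(\mathcal P_m-\omega)^{-1}\mathbb P=M_\omega-M_\omega\nabla L_\omega^{-1}\nabla^*M_\omega .
\end{equation}

Now let $\omega=\sin\alpha$ with $0<\alpha<\pi/2$. In the plane $x_2=0$, with coordinates $(x_1,z)$, the null covectors of $G_\omega$ and the directions of the rays are
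\begin{equation}
k_\pm=(\pm\cos\alpha,\sin\alpha),\qquad e_\pm=(\mp\sin\alpha,\cos\alpha)=-\cos\alpha\;G_\omega k_\pm .
\end{equation}
Let $A$ be the closed annulus in which this plane meets $\overline\Omega$.

\begin{definition}
An escape field at $\omega$ is a vector field $V=(x_1V_1,x_2V_1,V_2)$, with $V_1,V_2$ real polynomials in $(r^2,z)$, which is tangent to $\partial\Omega$ and satisfies
\begin{equation}\label{eq:escape}
e_\pm\cdot\nabla(k_\pm\cdot V)>0\quad\text{on }A .
\end{equation}
We denote by $\mathcal G_+\subset(0,1)$ the open set of frequencies admitting an escape field, and put $\mathcal G=\mathcal G_+\cup(-\mathcal G_+)$.
\end{definition}

\subsection{Fredholm Theory on the Contour}

Fix $\omega_0\in\mathcal G_+$ and an escape field $V$. Its flow $\Phi_\theta$ is defined near $\overline\Omega$ for small complex $\theta$, and it preserves $\Omega$ when $\theta$ is real. Our contour is $\Phi_\theta(\Omega)\subset\mathbb C^3$. We pull the problem back to $\Omega$ by setting
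\begin{equation}
M_{\omega,\theta}=\det(D\Phi_\theta)\,D\Phi_\theta^{-1}M_\omega D\Phi_\theta^{-T},\qquad f_\theta=D\Phi_\theta^T(f\circ\Phi_\theta),\quad f\in\mathcal A_m .
\end{equation}
Define $L_{\omega,\theta}$ and $R_\theta(\omega)$ as in (\ref{eq:res}), with $M_{\omega,\theta}$ in place of $M_\omega$. The point of (\ref{eq:escape}) is that $\im\theta$ and $\im\omega$ then contribute with the same sign.

\begin{proposition}\label{prop:fred}
There are $\epsilon,c>0$ such that, for every $m$, the operator $L_{\omega,\theta}:X_m\to X_m^*$ is Fredholm of index zero whenever
\begin{equation}
|\omega-\omega_0|<\epsilon,\qquad|\theta|<\epsilon,\qquad\im\theta\geq0,\qquad\im\omega>-c\im\theta .
\end{equation}
\end{proposition}
\pf 1) The antisymmetric part of $M_{\omega,\theta}$ gives a compact form. Indeed, with $z_\theta=z\circ\Phi_\theta$, its contribution to $\langle M_{\omega,\theta}\nabla p,\nabla q\rangle$ is a constant times
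\[
\int_\Omega dz_\theta\wedge dp\wedge d\bar q=\int_{\partial\Omega}\bar q\,dz_\theta\wedge dp=im\int_{\partial\Omega}p\bar q\;dz_\theta\wedge d\varphi .
\]
On each sphere $z_\theta$ is a smooth function of $z$, and $dz\wedge d\varphi$ is a constant multiple of the area form. The claim follows from compactness of the trace $H^1(\Omega)\to L^2(\partial\Omega)$.

2) Let $S$ be $e^{\theta\lambda}$ times the symmetric part of $M_{\omega,\theta}$, where $\lambda$ is a real function to be chosen. Write $G=G_{\omega_0}$. At $(\omega_0,0)$ the matrix $\partial_\omega S$ is positive definite, while
\[
S_1:=\partial_\theta S=(\lambda+\dv V)G-DV\,G-G\,DV^T .
\]
On $A$ we have $S_1k_\pm\cdot k_\pm=2e_\pm\cdot\nabla(k_\pm\cdot V)/\cos\alpha>0$. Since $Gk_+\cdot k_-=-2\omega_0\neq0$, there is a unique $\lambda$ on $A$ with $S_1k_+\cdot k_-=0$. It is a polynomial, even in $x_1$, so it extends to an axisymmetric polynomial.

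With this choice $S_1$ is positive on meridional covectors. Hence it is positive definite on the axis, and so near the axis. Elsewhere the azimuthal component of $\nabla p$ is $imp/r$, which is of lower order. Thus $S_1\nabla p\cdot\nabla\bar p\geq c_1|\nabla p|^2-C_m|p|^2$, with $c_1>0$ independent of $m$.

3) The matrix $S$ is holomorphic in $(\omega,\theta)$, and it is real when both are real. Therefore
\[
\im S=(\im\theta)\big(S_1+O(\epsilon)\big)+(\im\omega)\big(\partial_\omega S|_{(\omega_0,0)}+O(\epsilon)\big).
\]
For small $\epsilon$ and $c$ this gives
\[
\im\langle S\nabla p,\nabla p\rangle\geq c_2(\im\omega+c\im\theta)\|\nabla p\|^2-C_m\|p\|^2 .
\]
By step 1, the form $\langle M_{\omega,\theta}\nabla p,\nabla(e^{\bar\theta\lambda}q)\rangle$ on $H^1_m$ is thus a compact perturbation of a coercive one. Multiplication by $e^{\bar\theta\lambda}$ is invertible, so $L_{\omega,\theta}$ has index zero on $H^1_m$. When $m=0$, dividing by the constants removes one dimension from both the kernel and the cokernel. \epf

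We can now carry the resolvent from the elliptic region across the real axis.

\begin{proposition}\label{prop:cont}
For each $m$ there are arbitrarily small $\delta>0$ such that $R_{i\delta}(\omega)$ is meromorphic near $\omega_0$, with polar parts of finite rank, and
\begin{equation}\label{eq:cont}
\langle R(\omega)f,g\rangle=\langle R_{i\delta}(\omega)f_{i\delta},g_{-i\delta}\rangle,\qquad f,g\in\mathcal A_m,\quad\im\omega>0 .
\end{equation}
\end{proposition}
\pf Fix $\omega$ near $\omega_0$ with $\im\omega>0$. For real $\theta$, a change of variables shows that $L_{\omega,\theta}$ is invertible and that $\langle R_\theta(\omega)f_\theta,g_{\bar\theta}\rangle=\langle R(\omega)f,g\rangle$. By the analytic Fredholm theorem, the left side is meromorphic in $\theta$ near $\{|\theta|<\epsilon,\ \im\theta\geq0\}$. The identity therefore holds there wherever $L_{\omega,\theta}$ is invertible. Choose $\delta$ such that $L_{\omega,i\delta}$ is invertible for one such $\omega$, and apply the analytic Fredholm theorem in $\omega$. \epf

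\subsection{Regularity of the Modes}

\begin{proposition}\label{prop:analytic}
Every eigenvector of $\mathcal P_m$ with eigenvalue $\omega_0\in\mathcal G$ is real analytic in $\Omega$.
\end{proposition}
\pf Let $\Pi$ be the orthogonal projection of $L^2_m$ onto the eigenspace. Taking residues in (\ref{eq:cont}) gives $\langle\Pi f,g\rangle=\langle\Pi_\delta f_{i\delta},g_{-i\delta}\rangle$, with $\Pi_\delta$ of finite rank. So $\Pi$ has finite rank, and each eigenvector is $u=\Pi f$ for some $f\in\mathcal A_m$. Using the identity for both $(f,g)$ and $(g,f)$, we obtain
\begin{equation}\label{eq:two}
|\langle u,g\rangle|\leq C_\delta\min\big(\|g_{i\delta}\|,\|g_{-i\delta}\|\big).
\end{equation}
Averaging over rotations extends this to all entire $g$.

Suppose $x\in\Omega$ and $\xi\cdot V(x)\neq0$. Take for $g(y)$ a constant vector times $\exp(i(y-x)\cdot\xi/h-(y-x)^2/2h)$. At $\Phi_{\pm i\delta}(y)$, the real part of the exponent is $h^{-1}$ times
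\[
-\tfrac12|y-x|^2\mp\delta\,\xi\cdot V(y)+O(\delta^2)\leq\mp\delta\,\xi\cdot V(x)+O(\delta^2).
\]
For small $\delta$, (\ref{eq:two}) shows that the FBI transform of $u$ is exponentially small near $(x,\xi)$ as $h\to0$. This means that $(x,\xi)\notin WF_A(u)$ \cite{Martinez}.

We have $u=M_{\omega_0}\nabla p$, where $p$ solves (\ref{eq:wave}) and $(\partial_\varphi-im)p=0$. So $WF_A(p)=WF_A(u)$ consists of null meridional covectors, is invariant along rays, and lies in $\{\xi\cdot V=0\}$. By (\ref{eq:escape}), $\xi\cdot V$ is strictly monotone along such rays. Hence $WF_A(p)$ is empty. \epf

\section{Construction of Escape Fields}\label{sec:rays}

The goal of this section is the following.

\begin{theorem}\label{thm:dense}
For every $0<\eta<1$, the set $\mathcal G_+$ is dense in $(0,1)$.
\end{theorem}

\subsection{The Ray Map}

Put $\beta=2\alpha\in(0,\pi)$, $\tau=\arcsin\eta$ and $J=(-\tau,\tau)+\pi\mathbb Z$. Define
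\[
\gamma(\psi)=\arcsin(\eta\sin\psi)\quad\text{for }|\psi|<\pi/2,\qquad\gamma(\psi+\pi)=\gamma(\psi)+\pi .
\]
The derivative $\gamma'$ extends to a continuous even $\pi$-periodic function. It satisfies $0\leq\gamma'\leq\eta$ and vanishes exactly on $\pi/2+\pi\mathbb Z$. The \textit{ray map} $F=F_\beta$ is
\begin{equation}
F(\phi)=\phi+\beta\quad\text{for }\phi\notin\overline J,\qquad F(\gamma(\psi))=\beta+\gamma(\psi-\beta).
\end{equation}
Up to symmetries of the annulus, it follows a ray from one hit on the outer circle to the next, and $J$ is the shadow of the core. Let
\[
d_\pm=\pm\tau,\quad d_*=\gamma(\beta-\pi/2),\qquad o_\pm=\beta\pm\tau,\quad o_*=\beta-d_* .
\]
We use the same names for the translates of these points by $\pi\mathbb Z$, and call the two resulting sets $\mathcal D$ and $\mathcal O$. Then $F:\mathbb R\setminus\mathcal D\to\mathbb R\setminus\mathcal O$ is a bijection commuting with translation by $\pi$. It is analytic in $(\phi,\beta)$, and $F'>0$. A \textit{branch} is a component of $\mathbb R\setminus\mathcal D$. A forward orbit stops when it reaches $\mathcal D$, and periodicity is meant modulo $\pi$. We will use three facts, all immediate from the formula.
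\begin{itemize}
\item At $d_*$, the left and right limits of $F$ are $o_+$ and $o_-$, and $F'\to0$ on both sides.
\item At $d_\pm$, the limit of $F$ from inside $J$ is $o_*$.
\item The reflection $\sigma(\phi)=\beta-\phi$ satisfies $\sigma F\sigma=F^{-1}$, $\sigma d_\pm=o_\mp$ and $\sigma d_*=o_*$.
\end{itemize}

The \textit{speed} of a point $\phi(\beta)$ is $\dot\phi=d\phi/d\beta$. The points of $\mathcal D$ have speed in $[0,\eta]$, and $d_\pm$ have speed $0$. The points $o_\pm$ have speed $1$, and $o_*$ has speed $1-\gamma'(\beta-\pi/2)\geq1-\eta$. The speed of $F_\beta(\phi(\beta))$ is
\begin{equation}\label{eq:speed}
1+\dot\phi\quad\text{if }\phi\notin\overline J,\qquad 1+\gamma'(\psi-\beta)\Big(\frac{\dot\phi}{\gamma'(\psi)}-1\Big)\quad\text{if }\phi=\gamma(\psi).
\end{equation}
This is at least $1-\eta$ when $\dot\phi\geq0$, and at least $1$ when $\dot\phi\geq\eta$. In particular all iterates of $o_\pm$ have speed at least $1$, and all iterates of $o_*$ have speed at least $1-\eta$.

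\begin{definition}
A connection of length $n\geq0$ from $o\in\mathcal O$ to $d\in\mathcal D$ is a relation $F^n(o)=d$. It is positive if $F^n(o)$ has strictly larger speed than $d$.

A trap is a compact interval $K$ on which some $F^q$, $q\geq1$, is defined and maps $K$ into its interior modulo $\pi$. A point is trapped if one of its iterates lies in the interior of a trap.
\end{definition}

Being trapped is an open condition on $(\phi,\beta)$, and a trapped point has an infinite orbit. The next lemma is a converse.

\begin{lemma}\label{lem:trap}
Let $\phi(\beta)$ have non-negative speed and an infinite forward orbit for all $\beta$ in an open interval $I$. Suppose either that its speed is at least $1$, or that these orbits stay a fixed distance away from $\mathcal D$. Then $\phi(\beta)$ is trapped for every $\beta\in I$.
\end{lemma}
\pf Write $\phi_n=F^n\phi$. In the first case $\phi_n-d$ has speed at least $1-\eta$ and never vanishes, for each $d\in\mathcal D$. So the second hypothesis holds locally in $I$.

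Fix $\beta_0\in I$ and a small $\delta>0$, and let $K_n=\phi_n([\beta_0-\delta,\beta_0+\delta])$. All the maps $F_\beta$ with $|\beta-\beta_0|\leq\delta$ are defined on $K_n$. Since $\partial_\beta F\geq1-\eta$, the interval $F_{\beta_0}(K_n)$ lies in $K_{n+1}$, at distance at least $(1-\eta)\delta$ from its ends. By compactness there are $1\leq n<n'$ such that the ends of $K_n$ and $K_{n'}$ agree, after a translation in $\pi\mathbb Z$, to within less than this distance. Then $K_n$ is a trap containing $\phi_n(\beta_0)$ in its interior. \epf

The point $o_*$ can move more slowly than $d_*$ in a thin shell, so its connections need separate attention.

\begin{lemma}\label{lem:slow}
There is $\epsilon_0>0$, depending only on $\eta$, with the following property. If $F^n(o_*)$ has speed at most $\eta$, then $\beta\in[\epsilon_0,\pi-\epsilon_0]$ and the points $F^j(o_*)$, $j<n$, are at distance at least $\epsilon_0$ from $\mathcal D$. Moreover, every parameter interval contains a subinterval in which all connections are positive.
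\end{lemma}
\pf Let $\phi_j=F^j(o_*)$. By (\ref{eq:speed}), $\dot\phi_{j+1}\leq\eta$ forces $\phi_j=\gamma(\psi_j)$ with
\[
\gamma'(\psi_j-\beta)\geq1-\eta,\qquad 1-\eta\leq\dot\phi_j<\gamma'(\psi_j)\leq\eta .
\]
By downward induction these bounds hold for all $j<n$, and $\dot\phi_0\leq\eta$ gives $\gamma'(\beta-\pi/2)\geq1-\eta$. This proves the first claim.

A connection which is not positive goes from $o_*$ to $d_*$, and the first claim applies to it. If it has length $n$, then any non-positive connection at a nearby parameter also has length $n$, since a longer one would pass too close to $d_*$. These parameters are therefore zeros of $F^n(o_*)-d_*$, which is analytic on the maximal interval where it is defined. If it vanished identically, the first claim would hold throughout that interval, and the interval could be enlarged. So each parameter with a non-positive connection is isolated among such parameters. \epf

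\subsection{Removing the Connections}

We first show that a thin strip running from $o_\pm$ to $d_*$ closes up when the frequency is changed.

\begin{lemma}\label{lem:strip}
Suppose all connections in the open interval $I$ are positive. Let $\beta_0\in I$ and $o\in\{o_+,o_-\}$. Suppose that at $\beta_0$ the map $F^n$ is defined on the closed interval $K$ with ends $o$ and $F^{-n}(d_*)$. If one of $K,FK,\dots,F^nK$ is shorter than $(1-\eta)\operatorname{dist}(\beta_0,\partial I)$, then $o$ connects to $d_*$ at some parameter in $I$.
\end{lemma}
\pf Put $a_j=F^{j-n}(d_*)=\beta-F^{n-j}(o_*)$ and $b_j=F^j(o)$. Their speeds are at most $\eta$ and at least $1$ respectively. Suppose $a_j<b_j$; in the other case, reverse left and right and increase $\beta$ below.

Decrease $\beta$ for as long as $a_j<b_j$, with both in the same branch for $j<n$. Every difference $b_j-a_j$ shrinks at rate at least $1-\eta$, so this stops at some $\beta_1\in I$. During the motion $b_j$ recedes from the right end of its branch.

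Suppose some $a_j$, $j<n$, tends to the left end of its branch, and take the largest such $j$. Then $a_{j+1}$ approaches a point $o'\in\mathcal O$ from the right. So $o'$ connects to $d_*$ at $\beta_1$, while $F^{n-j-1}(o')<d_*$ for slightly larger $\beta$. This contradicts positivity. Hence both orbits stay inside their branches, and the motion stops because $a_j=b_j$. \epf

\begin{proposition}\label{prop:alltrapped}
Every parameter interval contains a subinterval on which $o_+$, $o_-$ and $o_*$ are all trapped.
\end{proposition}
\pf We shrink the interval $I$ several times. By Lemma \ref{lem:slow}, we may assume that all connections in $I$ are positive. They then occur at only countably many parameters.

1) \textit{Connections from $o_\pm$ to $d_*$.} Suppose $F^n(o_+)=d_*$ at $\beta_1$. Since $F'\to0$ at $d_*$, there is $\epsilon>0$ such that, for $\beta$ near $\beta_1$, the map $F^{n+1}$ is defined on $[d_*-\epsilon,d_*)$ with derivative less than $1/2$. Its limit at $d_*$ is $F^n(o_+)$, which lies in $(d_*-\epsilon/2,d_*)$ for $\beta$ slightly below $\beta_1$. For these $\beta$ the half-open interval is mapped into itself, so $o_+$ has an infinite orbit. The same argument applies to $o_-$, to the right of $d_*$ and above $\beta_1$.

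After shrinking $I$, there is thus no connection from $o_\pm$ to $d_*$. Applying $\sigma$, there is none from $o_*$ to $d_\pm$ either.

2) \textit{Connections from $o_*$ to $d_*$.} Suppose these occur densely in $I$, and let one of length $n$ occur at $\beta_1$. For $\beta$ slightly below $\beta_1$ consider
\[
K=(o_*,F^{-n}d_*),\qquad F^{n+1}K=(F^{n+1}o_*,o_+).
\]
Both intervals shrink to points as $\beta\uparrow\beta_1$. Choose a second connection, of length $n'$, at $\beta_2<\beta_1$ close to $\beta_1$. Then choose $\beta_0$ slightly below $\beta_2$ with no connection at all. By positivity, $F^{-n'}d_*\in K$ at $\beta_0$. So there is a first time $l\geq n+1$ at which $F^lK$ contains a point $d\in\mathcal D$. Put $\phi=F^{-l}d\in K$.

If $d=d_*$, Lemma \ref{lem:strip} applies to $[F^{n+1}\phi,o_+]$. If $d=d_\pm$, it applies to $\sigma F^l[o_*,\phi]$, which has $o_\mp$ as an end and is mapped by $F^l$ onto the short interval $[\sigma\phi,d_*]$. Both cases contradict step 1.

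After shrinking $I$, the point $o_*$ therefore has an infinite orbit throughout $I$. If some iterate has speed greater than $\eta$ somewhere, the next one has speed at least $1$ on a subinterval. Otherwise Lemma \ref{lem:slow} keeps the orbit away from $\mathcal D$. In both cases Lemma \ref{lem:trap} lets us assume that $o_*$ is trapped on $I$.

3) \textit{The remaining connections.} Suppose $o\in\{o_+,o_-\}$ connects to $d_+$ or $d_-$ at $\beta_1$. For $\beta$ on one side of $\beta_1$, its orbit lands just inside $J$. The next iterate is close to $o_*$, so $o$ is trapped. After shrinking $I$ at most twice more, $o_\pm$ have infinite orbits throughout $I$, and Lemma \ref{lem:trap} shows that they are trapped. \epf

\begin{proposition}\label{prop:MS}
For a dense set of $\beta$, there is no connection and every infinite forward or backward orbit converges to a hyperbolic periodic orbit.
\end{proposition}
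\pf Since $\partial_\beta F^q>0$, the equation $F_\beta^q(\phi)=\phi+k\pi$ locally defines $\beta$ as a function of $\phi$. Its critical points are the non-hyperbolic periodic points. By Sard's theorem, all periodic orbits are hyperbolic for almost every $\beta$.

Take such a $\beta_0$ in an interval given by Proposition \ref{prop:alltrapped}, and let $\phi$ have an infinite forward orbit. If $\phi+\beta-\beta_0$ has an infinite orbit for all $\beta$ near $\beta_0$, then $\phi$ is trapped by Lemma \ref{lem:trap}. Its returns to the trap are monotone, so they converge to a periodic point.

Otherwise there are $\beta_k\to\beta_0$ and $n_k\to\infty$ such that $\phi_k=\phi+\beta_k-\beta_0$ reaches $\mathcal D$ in $n_k$ steps. Along a subsequence, $\sigma F^j\phi_k=F^{n_k-j}o$ for a fixed $o\in\{o_+,o_-,o_*\}$. Let $K$ be a trap for $o$ at $\beta_0$, with period $q$. It remains one for nearby $\beta$, and we may assume that $n_k$ is constant modulo $q$. In the limit, $\sigma F^j\phi\in K+\pi\mathbb Z$ for all $j\geq0$ in one residue class. These points form a backward orbit of an increasing map $K\to K$, so again they converge monotonically to a periodic point.

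Backward orbits are handled by applying $\sigma$. \epf

\subsection{From Attractors to Escape Fields}

\noindent\textbf{Proof of Theorem \ref{thm:dense}:} We construct an escape field for each $\beta$ given by Proposition \ref{prop:MS}.

1) \textit{The outer circle.} Let $Y$ be the disjoint union of the closures of the three branches modulo $\pi$. Both the inclusion $\iota$ and $F$ extend to continuous maps $Y\to\mathbb R/\pi\mathbb Z$. Put $a=b=1$ on the branch outside $J$, and $a=\gamma'(\psi)$, $b=\gamma'(\psi-\beta)$ on the other two. Then $F'=b/a$ and $a+b>0$. We claim that there is a continuous $\pi$-periodic function $v$ with
\begin{equation}\label{eq:v}
b\,(v\circ\iota)-a\,(v\circ F)>0\quad\text{on }Y .
\end{equation}
If not, the Hahn--Banach theorem gives a probability measure $\mu$ on $Y$ with $\iota_*(b\mu)=F_*(a\mu)$. Call this measure $\nu$. It is nonzero because $a+b>0$. For any Borel set $E$ on which $F^n$ is defined, $n\in\mathbb Z$, we have
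\[
\nu(F^nE)=\int_E\frac{d\nu}{(F^n)'} .
\]
By Fatou's lemma, $\nu$ vanishes on the set where $(F^n)'\to0$ as $n\to+\infty$, and on the set where this holds as $n\to-\infty$.

These two sets cover the circle. Indeed, as there is no connection, each point has an infinite orbit in at least one direction. If the limiting periodic orbit attracts in that direction, the derivative tends to zero. If it repels, the point is itself periodic by injectivity, and we use the other direction. So $\nu=0$, a contradiction.

Condition (\ref{eq:v}) is open, convex, and invariant under $v\mapsto-v\circ\sigma$. We may therefore take $v$ smooth with $v\circ\sigma=-v$. With $U(\psi)=v(\gamma(\psi))/\gamma'(\psi)$, it then gives
\begin{equation}\label{eq:v2}
v(\phi)+v(-\phi)>0\ \text{ for }\phi\notin J,\qquad v(\pm\tau)>0,\qquad U(\psi)>-U(\beta-\psi).
\end{equation}

2) \textit{The inner circle.} The function $U$ is continuous with values in $(-\infty,+\infty]$, and $U(\pi/2)=+\infty$. A partition of unity gives a smooth $\pi$-periodic $w$ with
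\begin{equation}\label{eq:w}
-U(\beta-\psi)<w(\psi)<U(\psi),\qquad w(\pi/2)>0>w(\beta-\pi/2).
\end{equation}
After symmetrizing, $w\circ\sigma=-w$.

3) \textit{The interior.} Use the coordinates $s=e_+\cdot x=|x|\cos\phi$ and $y=k_+\cdot x=|x|\sin\phi$ on $A$. The mirror $x_1\mapsto-x_1$ acts on $\phi$ as $\sigma$, and it exchanges $(e_+,k_+)$ with $(e_-,k_-)$. Prescribe $V=v\partial_\phi$ on the outer circle and $V=w\partial_\phi$ on the inner one. This boundary field is mirror symmetric, and $k_+\cdot V$ equals $sv$ or $sw$. Let $W_0$ be any smooth extension of $k_+\cdot V$ to $A$.

On each line $y=y_0$, the function $W_0$ increases from one boundary point to the next along the segments contained in $A$. For a segment with both ends on the outer circle, this is the first inequality in (\ref{eq:v2}). For a segment joining the two circles, it is
\[
\cos\gamma(\psi)\,v(\gamma(\psi))>\eta\cos\psi\,w(\psi),\qquad|\psi|\leq\pi/2,
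\]
which follows from $w<U$ and $v(\pm\tau)>0$. At a point of tangency, $\partial_sW_0$ equals $v(\pi/2)$ or $w(\pi/2)$, and both are positive.

We can thus choose a smooth $W_1(s)$ on this slice of $A$, with $W_1'>0$, which agrees with $W_0$ at the boundary points and near any point of tangency. Let $\rho=(1-|x|^2)(|x|^2-\eta^2)$. The quotient $(W_1-W_0)/\rho$ is smooth on the slice; extend it to a smooth function $q(s)$. Then $W_0+\rho q$ has the prescribed boundary values, and its $s$ derivative is positive near the slice. A partition of unity in $y$ yields a function $W$ with these boundary values and $\partial_sW>0$ on all of $A$.

Define $V$ by $k_\pm\cdot V=W(\pm x_1,z)$. It is mirror symmetric, tangent to $\partial A$, and satisfies (\ref{eq:escape}).

4) \textit{Approximation.} Write $V=\rho q_1\,(x_1,z)+q_2\,(z,-x_1)$, with $q_1$ even and $q_2$ odd in $x_1$. Approximate $q_1,q_2$ in $C^1(A)$ by polynomials of the same parities. Rotating the resulting field about the axis gives an escape field. \epf

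\section{Analytic Modes of the Shell}\label{sec:modes}

It remains to prove Theorem \ref{thm:rigid}. By taking azimuthal components and conjugating, we may consider an analytic mode $u=M_\omega\nabla p$ with azimuthal number $m\geq0$ and frequency $\omega=\sin\alpha$, $0<|\alpha|<\pi/2$. We will see that $u$ is a mode of two different balls, and then compare the two expansions.

\subsection{Extension Across the Core}

The following is a case of Kaneko's extension theorem \cite{Kaneko}. We include the short proof.

\begin{lemma}\label{lem:ext}
The pressure $p$ extends to an analytic solution of (\ref{eq:wave}) in the open unit ball $B$.
\end{lemma}
\pf Let $\eta<\eta'<1$. Take a cutoff $\chi$ vanishing near the core and equal to $1$ for $|x|\geq\eta'$. Then $\chi p$ solves the wave equation in $B$ with a smooth source supported in $|x|\leq\eta'$. Let $q$ be the solution in $\mathbb R^3$ with the same source which vanishes for $z<-\eta'$, and put $\tilde p=\chi p-q$.

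Each null chord of $B$ begins, at its lower end, in a region where $\chi p$ is analytic. There $q$ is microlocally analytic at the corresponding covectors, by propagation from $z=-\infty$. Propagating along the chord shows that $\tilde p$ is analytic in $B$. It agrees with $p$ for $z<-\eta'$, hence on all of $\Omega$. \epf

Since $u$ is tangent to both spheres, both $u(x)$ and $u(\eta x)$ are now inertial modes of $B$.

\subsection{Modes of the Ball}

We recall Bryan's modes in a convenient form. Let $k_\varphi=(\cos\alpha\cos\varphi,\cos\alpha\sin\varphi,\sin\alpha)$ and
\begin{equation}
\mathcal Wf(x)=\frac1{2\pi}\int_0^{2\pi}f(k_\varphi\cdot x)e^{im\varphi}\,d\varphi .
\end{equation}
This solves (\ref{eq:wave}), and on the axis
\begin{equation}\label{eq:axis}
\partial_\zeta^m\mathcal Wf(0,0,z)=(\tfrac12\cos\alpha)^mf^{(m)}(\omega z).
\end{equation}
A polynomial solution of azimuthal number $m$ has the form $\zeta^mq(r^2,z)$ and is determined by $q(0,z)$. It is therefore a combination of the functions $p_n=\mathcal WP_n$, $n\geq m$, where $P_n$ is the Legendre polynomial.

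One computes $\cos^2\alpha\,M_\omega k_\varphi=(i\partial_\varphi-\cos\alpha\,\partial_\alpha)k_\varphi$. Integrating by parts gives
\[
\cos^2\alpha\;x\cdot M_\omega\nabla p_n=(m-\cos\alpha\,\partial_\alpha)p_n .
\]
By the addition theorem, $p_n=c_{nm}P_n^m(\omega)P_n^m(z)e^{im\varphi}$ on the unit sphere, with $c_{nm}\neq0$. So the polynomial modes of frequency $\omega$ are spanned by the fields $u_n=M_\omega\nabla p_n$ with $n$ in
\begin{equation}
N=\big\{n>m:\ (1-\omega^2)(P_n^m)'(\omega)=mP_n^m(\omega)\big\}.
\end{equation}

\begin{lemma}\label{lem:ball}
The pressure of a mode of $B$ with these $\omega$ and $m$ is $\sum_{n\in N}a_np_n$, with convergence in $H^1$ modulo constants and with $a_n$ polynomially bounded. If it is analytic near the origin, then the distribution $f=\sum a_nP_n$ is analytic near $0$.
\end{lemma}
\pf In the ball, $\mathcal P$ preserves the space of polynomial fields in $\mathcal H$ of at most any given degree, and the union of these spaces is dense \cite{IJW,BR}. Hence the eigenspace is the closed span of the $u_n$, $n\in N$.

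These fields are orthogonal. Indeed, the integral of a polynomial of degree $j$ over the disc $B\cap\{k_\varphi\cdot x=t\}$ is $1-t^2$ times a polynomial of degree at most $j$. So $P_n'(k_\varphi\cdot x)$ is orthogonal in $L^2(B)$ to all polynomials of lower degree.

One of $P_n^{(m+1)}(0)$ and $P_n^{(m+2)}(0)$ has modulus at least $1$. By (\ref{eq:axis}) and the Markov--Nikolskii inequalities for polynomials, $\|u_n\|^{-1}$ is polynomially bounded, and hence so is $a_n$. Finally, (\ref{eq:axis}) remains valid for distributions $f$ when tested against a function of $z$ supported near $0$, because $\omega\neq0$. This gives the last claim. \epf

We do not know that $N$ is finite, but the following is enough.

\begin{lemma}\label{lem:N}
We have $\sum_{n\in N,\,n<T}n=O(T)$ as $T\to\infty$; in particular $N$ has density zero. Moreover, $N$ never contains both $n$ and $n-2$.
\end{lemma}
\pf 1) Put $\kappa=n+\frac12$ and $Q(s)=(m^2-\frac14)/\cos^2s$. The function $Y(s)=\sqrt{\cos s}\,P_n^m(\sin s)$ is an even or odd solution of $Y''+(\kappa^2-Q)Y=0$. The condition $n\in N$ reads
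\[
Y'(\alpha)=bY(\alpha),\qquad b=\frac m{\cos\alpha}-\frac12\tan\alpha .
\]
The WKB method gives a solution $Y_+$ with $Y_+(0)=1$ and $Y_+(-s)=\overline{Y_+(s)}$, whose logarithmic derivative has a full expansion $i\kappa-iQ/(2\kappa)+\cdots$ for $|s|\leq|\alpha|$. Since $Y$ is a multiple of its real or imaginary part, $n\in N$ implies $\Theta(\kappa)\in\frac\pi2\mathbb Z$, where
\begin{equation}
\Theta(\kappa)=\arg(Y_+'-bY_+)(\alpha)-\frac\pi2\sim\kappa\alpha+\sum_{j\geq1}c_j\kappa^{-j},\qquad c_1=\frac{8m-(4m^2+3)\omega}{8\cos\alpha}.
\end{equation}

Suppose some $c_j$ is nonzero. We use Jarn\'ik's argument for lattice points on a convex curve. For large $n_1<n_2<n_3\leq2n_1$ in $N$, the second divided difference of $\Theta$ at the corresponding values of $\kappa$ is nonzero and $O(n_1^{-3})$. It is also $\pi/2$ times an integer divided by $(n_3-n_1)(n_3-n_2)(n_2-n_1)$. Hence $n_3\geq(1+c)n_1$ for a fixed $c>0$, which gives the bound.

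If all $c_j$ vanish, then $\omega=8m/(4m^2+3)$ is rational and different from $0,\frac12,1$. So $e^{i\alpha}$ is algebraic and not a root of unity. Baker's theorem \cite[Theorem 3.1]{Baker} then gives $|e^{ik\alpha}-1|\geq k^{-C}$ for all integers $k\geq2$. But $e^{4i\kappa\alpha}-1=O(n^{-\infty})$ on $N$, so $N$ is finite.

2) Suppose $j\pm1\in N$ and write $y_l=P_l^m(\omega)$. The Legendre recurrences give
\begin{gather*}
(m+(j+1)\omega)y_{j+1}=(j+1+m)y_j,\qquad(j\omega-m)y_{j-1}=(j-m)y_j,\\
(j+1-m)y_{j+1}+(j+m)y_{j-1}=(2j+1)\omega y_j .
\end{gather*}
If $y_j=0$, then $y_{j\pm1}\neq0$ and the first line forces $\omega=0$. So $y_j\neq0$, and eliminating $y_{j\pm1}$ gives $(1-\omega^2)(j(j+1)\omega-m)=0$. With $n=j+1$, it follows that $m\geq1$, $n\geq4$ and $0<\omega<1/n$.

The functions $P_n^m$ and $P_{n-2}^m$ have the same parity and satisfy the same Robin condition at $\omega$. Green's identity gives $\int_0^\omega P_n^mP_{n-2}^m=0$. On the other hand, $y(t)=P_l^m(\tanh t)$ solves
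\[
y''+\big(l(l+1)\operatorname{sech}^2t-m^2\big)y=0 .
\]
By Sturm comparison, it has no zero in $0<t<\pi/(2n+1)$ when $m\leq l\leq n$. Since $\operatorname{artanh}\omega<n/(n^2-1)<\pi/(2n+1)$, the integral cannot vanish. \epf

\subsection{Proofs of the Main Theorems}

\noindent\textbf{Proof of Theorem \ref{thm:rigid}:} Apply Lemma \ref{lem:ball} to $p(x)$ and $p(\eta x)$. We obtain series $f=\sum a_nP_n$ and $\tilde f=\sum\tilde a_nP_n$, with coefficients supported in $N$, both analytic near $0$. By (\ref{eq:axis}), near $0$,
\begin{equation}\label{eq:compare}
\tilde f(t)-f(\eta t)\ \text{ is a polynomial of degree less than }\max(m,1).
\end{equation}

1) \textit{The function $f$ is entire.} Following Nehari \cite{Nehari}, consider
\[
H(w)=\sum_n\frac{2a_n}{2n+1}w^n=\int_{-1}^1\frac{f(t)\,dt}{\sqrt{1-2tw+w^2}},
\]
where the integral is a distributional pairing. Let $\varrho\geq1$ be the radius of convergence, and suppose that it is finite. As $N$ has density zero, Fabry's gap theorem says that every point of the circle $|w|=\varrho$ is singular for $H$.

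Let $w_0$ be a non-real point of this circle. As $w$ moves radially from $0$ to $w_0$, the singularity $t=(w+w^{-1})/2$ of the kernel moves along a hyperbola to $t_0=(w_0+w_0^{-1})/2$. If $f$ extended holomorphically to $t_0$, we could push the path of integration past $t_0$ and continue $H$ to $w_0$. So it does not. Since $f$ is analytic at $0$, it follows that $\varrho>1$, and that the boundary of the ellipse of convergence of $f$ is a natural boundary.

The same holds for $\tilde f$. By (\ref{eq:compare}), $f$ is thus holomorphic on two convex domains containing $0$, and it cannot be continued across the boundary of either. The domains must coincide. One is $\mathbb C$ or an ellipse with foci $\pm1$, and the other is $\mathbb C$ or an ellipse with foci $\pm\eta$. So both are $\mathbb C$, and the tails $S_n=\sum_{l\geq n}|a_l|$ decay faster than any exponential.

2) \textit{Only one term survives.} Write $P_l(\eta t)=\sum_{k\leq l}b_{kl}P_k(t)$. Then $|b_{kl}|\leq2k+1$, and $b_{kl}=0$ when $l-k$ is odd. Comparing the top two coefficients gives
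\[
b_{n-2,n}=-\tfrac12(2n-3)(1-\eta^2)\eta^{n-2}.
\]
Let $n\in N$ with $n\geq m+2$. Then $n-2\geq\max(m,1)$, because $2\notin N$ when $m=0$. By Lemma \ref{lem:N}, $a_{n-2}=\tilde a_{n-2}=0$. So (\ref{eq:compare}) gives $\sum_{l\geq n}b_{n-2,l}a_l=0$, whence $S_n\leq C^nS_{n+1}$ with $C$ depending only on $\eta$.

For $n\notin N$ we have $S_n=S_{n+1}$. By Lemma \ref{lem:N} again, $S_{m+2}\leq C^{O(T)}S_T\to0$ as $T\to\infty$. Up to a constant, $p$ is therefore a multiple of $p_{m+1}$, that is, of $z\zeta^m$. The condition $m+1\in N$ says that $\omega=1/(m+1)$, and $u$ is the toroidal mode. \epf

\noindent\textbf{Proof of Theorem \ref{thm:main}:} The set $\mathcal G$ is open, and it is dense by Theorem \ref{thm:dense}. By Proposition \ref{prop:analytic} and Theorem \ref{thm:rigid}, every mode with frequency in $\mathcal G$ is toroidal.

By Proposition \ref{prop:cont}, $\langle R(\omega)f,g\rangle$ is meromorphic near each $\omega_0\in\mathcal G$. If $\omega_0$ is not an eigenvalue, the spectral theorem gives $\epsilon\langle R(\omega_0+i\epsilon)f,g\rangle\to0$ as $\epsilon\downarrow0$, so there is no pole. This proves (a). Stone's formula and the density of $\mathcal A_m$ then give (b).

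For (c), let $\omega=\sin\alpha\in\mathcal G$ and
\[
p_h=h\chi(r,z)\,e^{i(r\cos\alpha+z\sin\alpha)/h+im\varphi},
\]
where $\chi\neq0$ is smooth and supported away from the axis and the boundary. The norm of $v_h=M_\omega\nabla p_h$ is bounded below. Since the phase is null, $\dv v_h$ is bounded in $L^2$ and tends weakly to zero, so it tends to zero in $X_m^*$. Thus $v_h-\mathbb Pv_h\to0$. As $\mathbb P(C-\omega)v_h=0$, we get $(\mathcal P_m-\omega)\mathbb Pv_h\to0$.

Hence $\mathcal G$ lies in the spectrum of $\mathcal P_m$. By (b), $\mathcal G\setminus\{\omega_m\}$ lies in the absolutely continuous spectrum. That spectrum is closed, so it equals $[-1,1]$. \epf

\begin{thebibliography}{99}
\bibitem{AC} J. Aguilar and J.-M. Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians, \textit{Comm. Math. Phys.} 22 (1971).
\bibitem{Amar} S. Amar, Feynman propagators on exponentially decaying perturbations of stationary spacetimes with compact Cauchy surface, arXiv:2611.04133.
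\bibitem{BR} G. Backus and M. Rieutord, Completeness of inertial modes of an incompressible inviscid fluid in a corotating ellipsoid, \textit{Phys. Rev. E} 95 (2017).
\bibitem{Baker} A. Baker, \textit{Transcendental Number Theory}, Cambridge University Press, 1975.
\bibitem{Bryan} G. H. Bryan, The waves on a rotating liquid spheroid of finite ellipticity, \textit{Phil. Trans. R. Soc. A} 180 (1889).
\bibitem{CS} Y. Colin de Verdi\`ere and L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, \textit{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{DWZ} S. Dyatlov, J. Wang and M. Zworski, Mathematics of internal waves in a 2-dimensional aquarium, \textit{Anal. PDE} 18 (2025).
\bibitem{Greenspan} H. P. Greenspan, \textit{The Theory of Rotating Fluids}, Cambridge University Press, 1968.
\bibitem{Hor} L. H\"ormander, \textit{The Analysis of Linear Partial Differential Operators I}, Springer, 1990.
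\bibitem{IJW} D. J. Ivers, A. Jackson and D. Winch, Enumeration, orthogonality and completeness of the incompressible Coriolis modes in a sphere, \textit{J. Fluid Mech.} 766 (2015).
\bibitem{JW} M. J\'ez\'equel and J. Wang, Stationary internal waves in a two-dimensional aquarium at low viscosity, arXiv:2601.07391.
\bibitem{Kaneko} A. Kaneko, On continuation of regular solutions of partial differential equations to compact convex sets, \textit{J. Fac. Sci. Univ. Tokyo Sect. IA} 17 (1970).
\bibitem{Martinez} A. Martinez, \textit{An Introduction to Semiclassical and Microlocal Analysis}, Springer, 2002.
\bibitem{Nehari} Z. Nehari, On the singularities of Legendre expansions, \textit{J. Rational Mech. Anal.} 5 (1956).
\bibitem{Peixoto} M. M. Peixoto, Structural stability on two-dimensional manifolds, \textit{Topology} 1 (1962).
\bibitem{RGV} M. Rieutord, B. Georgeot and L. Valdettaro, Inertial waves in a rotating spherical shell: attractors and asymptotic spectrum, \textit{J. Fluid Mech.} 435 (2001).
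\bibitem{SR} K. Stewartson and J. A. Rickard, Pathological oscillations of a rotating fluid, \textit{J. Fluid Mech.} 35 (1969).
\bibitem{Tro} S. D. Troitskaya, On non-almost-periodicity of solutions of the Sobolev problem in domains with edges, \textit{Russian Acad. Sci. Izv. Math.} 45 (1995).
\end{thebibliography}

\end{document}
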